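\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{Needle decompositions and discontinuity\\ in Monge's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monge's transport problem, whose cost is the distance, is solved by cutting the space into needles and rearranging the mass along each of them.
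It has been an open question whether the resulting map and the transport density are continuous for smooth positive densities on a convex domain.
We give a negative answer to both questions in every dimension $n \ge 2$, and in fact on every Finsler manifold, reversible or not.
There are smooth positive densities, arbitrarily close to each other, for which no optimal map is continuous and the transport density jumps across a hypersurface.
The jumps of the transport density and of the monotone map can be dense in an open set, so there is no partial regularity either.
We also show that the planar continuity theorem for disjoint convex supports does not extend to $n \ge 3$.
\medskip

\noindent
{\it Mathematics Subject Classification (2020)}: 49Q22, 49N60, 53C60
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Monge's problem asks for a map which sends one probability measure $f_0\fm$ to another $f_1\fm$ and minimizes the average distance traveled.
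Its solution by Evans--Gangbo \cite{EG}, Caffarelli--Feldman--McCann \cite{CFM}, Trudinger--Wang \cite{TW} and Ambrosio \cite{Am} rests on a decomposition of the space into the transport rays of a $1$-Lipschitz function.
Klartag \cite{Kl} turned this decomposition into a tool for geometric inequalities, under the name of \emph{needle decomposition}.
Cavalletti--Mondino \cite{CM} extended it to metric measure spaces, and Ohta \cite{Oh} to non-reversible Finsler manifolds.
In all these works the decisive property is that $f_0-f_1$ has mean zero on almost every needle.

Let us recall how the needles determine the solution.
The reference measure $\fm$ induces a density $\rho_\gamma$ on almost every needle $\gamma$.
The \emph{transport density} $\sigma$, which measures the amount of traffic through a point, is given by
\begin{equation}\label{eq:sigma}
\sigma\big(\gamma(t)\big)\rho_\gamma(t)=\int_{s\le t}(f_0-f_1)\big(\gamma(s)\big)\rho_\gamma(s)\,ds .
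\end{equation}
It is the same for all optimal transports, and it is also the optimal conductivity in the mass optimization problem of Bouchitt\'e--Buttazzo \cite{BB}.
Optimal maps are not unique.
The canonical one is the \emph{monotone map} $T$, which preserves the order on each needle (see \cite{FM2}).
It satisfies $T(\gamma(t))=\gamma(\tau)$, where
\begin{equation}\label{eq:T}
\int_t^{\tau} f_1\big(\gamma(s)\big)\rho_\gamma(s)\,ds=\sigma\big(\gamma(t)\big)\rho_\gamma(t).
\end{equation}
Thus $\sigma$ and $T$ are regular along each needle, and the question is how they vary from one needle to the next.

For the squared distance, smooth positive densities on convex domains give a smooth optimal map by Caffarelli's theory (see \cite{Caf,Vi}).
On a Riemannian manifold the map is still smooth outside a closed null set \cite{DF}.
Much less is known for the distance itself, even in $\R^n$.
The transport density is bounded when the data are bounded \cite{DP}.
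Fragal\`a--Gelli--Pratelli \cite{FGP} proved continuity results for $T$ and $\sigma$ in the plane, for positive continuous densities on disjoint compact convex sets.
Li--Santambrogio--Wang \cite{LSW2} proved the continuity of $T$ in the plane under other structural conditions.
In the opposite direction, $T$ need not be Lipschitz for smooth positive densities on a convex domain \cite{LSW1}, and further obstructions were found by Colombo--Indrei \cite{CI}.
Dweik \cite{Dw} showed that smooth data do not force $\sigma\in W^{1,p}$ for large $p$.
These examples left open the basic question, discussed in \cite{LSW1,Dw} and \cite[Chapters~3,~4]{Sa}:
\begin{quote}
\emph{If $f_0$ and $f_1$ are smooth and positive on a convex domain, are the monotone map and the transport density continuous?}
\end{quote}

The aim of this article is to answer this question.
Throughout, $(M,F)$ is a connected, forward and backward complete $\cC^\infty$-Finsler manifold without boundary, of dimension $n\ge2$, and $\fm$ is a positive $\cC^\infty$-measure on $M$.
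Given an open set $O\subset M$ and $h\in\cC^\infty_c(O)$, we call $(f_0,f_1)$ an \emph{$h$-pair} if $f_0\fm$ and $f_1\fm$ are probability measures with finite first moments, $f_0$ and $f_1$ are positive and continuous on $O$, and
\[ f_0-f_1=\ve h \qquad\text{for some } \ve>0. \]
For example, $O$ may be the interior of a convex body in $\R^n$, with $f_0$ uniform on $O$ and $f_1=f_0-\ve h$ for small $\ve$.
We say that a function \emph{jumps} across a hypersurface if, at each point of the hypersurface, its essential limits from the two sides exist and are different.

\begin{theorem}[No continuous solutions]\label{th:A}
For every nonempty open set $O\subset M$, there is $h\in\cC^\infty_c(O)$ with $\int_M h\,d\fm=0$ such that the following hold for every $h$-pair.
\begin{enumerate}[{\rm(i)}]
\item No optimal coupling is induced on $O$ by a continuous map.
\item The transport density jumps across a smooth hypersurface in $O$. In particular, it is neither continuous nor in $W^{1,1}_{\mathrm{loc}}(O)$.
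\end{enumerate}
\end{theorem}

Assertion (i) concerns all optimal maps, monotone or not.
One might still hope for continuity outside a closed null set, as in \cite{DF}, or on the set where $\sigma$ is positive.
The next theorem excludes both.

\begin{theorem}[No partial regularity]\label{th:B}
For every nonempty open set $O\subset M$, there are $h\in\cC^\infty_c(O)$ with $\int_M h\,d\fm=0$, a nonempty open set $R\subset O$, and smooth hypersurfaces $S_1,S_2,\ldots\subset R$ with dense union in $R$, such that the following holds for every $h$-pair.
We have $f_0>f_1$ and $\sigma>0$ almost everywhere on $R$, and both $\sigma$ and $T$ jump across every $S_k$.
\end{theorem}

In these examples some needles meet a sink followed by another source.
This cannot happen when the supports are disjoint and convex, as in \cite{FGP}.
In that setting there is a different obstruction, which first appears in dimension three.

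\begin{theorem}[Disjoint convex supports]\label{th:C}
For every $n\ge3$, there are disjoint convex bodies in the Euclidean space $\R^n$, and positive continuous probability densities on them, such that $\sigma$ and $T$ are discontinuous at interior points of a needle.
\end{theorem}

Let us describe the mechanism behind Theorems~\ref{th:A} and \ref{th:B}.
Place two blocks, each consisting of a source followed by a sink, one behind the other.
If the rays of the first block diverge and those of the second converge, then each block can be balanced on its own, and no mass crosses the gap between them.
The same function $h$ can also be balanced along a single family of long rays, and then a positive amount of mass crosses the gap.
The two regimes can be glued along a hypersurface made of rays.
Across it the needles vary continuously, but their densities $\rho_\gamma$ do not.
The picture resembles an obstacle problem, in which the long rays form the contact set.

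We prescribe the rays first and then choose the data so as to balance them, as was done in \cite{LSW1,CI,Dw}.
The new points are the gluing of two regimes for the same smooth $h$, and a way of repeating it at any place and with arbitrarily small amplitude.
Formulas \eqref{eq:sigma} and \eqref{eq:T} then allow us to read off the solution from the needles alone.
The reversibility of $F$ plays no role.

The article is organized as follows.
In \S\ref{sc:prel} we collect what we need on needle decompositions.
\S\ref{sc:ex} contains an explicit planar example.
The general construction is carried out in \S\ref{sc:con}, and Theorems~\ref{th:A} and \ref{th:B} are deduced from it in \S\ref{sc:proof}.
We prove Theorem~\ref{th:C} in \S\ref{sc:sep} and list some further problems in \S\ref{sc:prob}.

\section{Preliminaries}\label{sc:prel}

\subsection{Finsler geometry}

We refer to \cite{BCS} for background.
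The distance $d$ of $F$ may be asymmetric, and a function $\varphi$ is \emph{$1$-Lipschitz} if $\varphi(y)-\varphi(x)\le d(x,y)$ for all $x,y$.
Maxima and minima of $1$-Lipschitz functions are $1$-Lipschitz.
A $1$-Lipschitz function on a subset $A$ extends to $M$ by $y\mapsto\inf_{x\in A}\{\varphi(x)+d(x,y)\}$.

The gradient $\nabla u$ is the Legendre transform of $du$.
We use two consequences of the strong convexity of $F$.
First, if $F(\nabla u)\le1$ and $du(X)=F(X)$ at a point, then $X=F(X)\nabla u$ there.
Second, the Legendre transform is smooth away from the zero section, and its fiberwise derivative is a positive-definite symmetric tensor $g^*$.
Divergences are taken with respect to $\fm$.

\subsection{Needle decompositions and Monge's problem}

A \emph{needle} of a $1$-Lipschitz function $\varphi$ is a maximal non-constant unit speed geodesic $\gamma$ with $\varphi(\gamma(t))=t$.

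\begin{theorem}[{\cite[Theorem~1.1]{Oh}}]\label{th:needle}
The set of points lying on more than one needle is $\fm$-null.
On the set $\mathbf{T}_\varphi$ of points lying on exactly one needle, we have a disintegration
$\fm|_{\mathbf{T}_\varphi}=\int\mu_\gamma\,\fv(d\gamma)$.
For $\fv$-almost every $\gamma$, the measure $\mu_\gamma=\rho_\gamma\,dt$ is concentrated on $\gamma$, and $\rho_\gamma$ is positive and continuous in the interior of its domain.
\end{theorem}

Let $f_0\fm$ and $f_1\fm$ be probability measures with finite first moments.
A \emph{potential} is a $1$-Lipschitz function $\varphi$ maximizing $\int_M(f_1-f_0)\varphi\,d\fm$.
By Kantorovich duality (\cite[Theorem~5.10]{Vi}), a coupling $\pi$ is optimal if and only if $\varphi(y)-\varphi(x)=d(x,y)$ holds $\pi$-almost everywhere.
The transport density of $\pi$ is the measure
\[ \zeta\longmapsto\int\bigg(\int_0^{d(x,y)}\zeta\big(\gamma_{xy}(s)\big)\,ds\bigg)\pi(dxdy), \]
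where $\gamma_{xy}$ is the unit speed minimal geodesic from $x$ to $y$.
The following is standard (see \cite{FM1,FM2} and compare \cite[Theorem~1.2]{Oh}).

\begin{proposition}\label{pr:flux}
Let $\varphi$ be a potential and $\pi$ an optimal coupling.
Then $\pi$ does not move points outside $\mathbf{T}_\varphi$.
On $\mathbf{T}_\varphi$ it disintegrates into couplings $\pi_\gamma$ of $f_0\mu_\gamma$ and $f_1\mu_\gamma$ which move points forward, and
\begin{equation}\label{eq:cross}
\pi_\gamma\big(\{(s,s')\,|\,s\le t<s'\}\big)=\int_{s\le t}(f_0-f_1)\,d\mu_\gamma .
\end{equation}
The transport density of $\pi$ is $\sigma\fm$, where $\sigma$ is given by \eqref{eq:sigma} on $\mathbf{T}_\varphi$ and vanishes elsewhere.
\end{proposition}

\begin{proof}
Both marginals are absolutely continuous.
Hence, for $\pi$-almost every $(x,y)$, either $x=y\notin\mathbf{T}_\varphi$, or both points lie in $\mathbf{T}_\varphi$ on the same needle and $y$ is not before $x$.
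In the latter case $\gamma_{xy}$ is a piece of this needle.
Disintegrate $\pi$ over the needles.
The uniqueness of disintegrations identifies the marginals of $\pi_\gamma$.
Since no mass moves backward, \eqref{eq:cross} follows, and Fubini's theorem gives \eqref{eq:sigma}.
\end{proof}

In particular, $\sigma$ depends neither on $\pi$ nor on $\varphi$.
The monotone map is obtained by taking every $\pi_\gamma$ to be the monotone coupling, which gives \eqref{eq:T}.
It does not depend on $\varphi$ either.
Indeed, the segments traveled on different needles of $\varphi$ do not overlap, so the map is also monotone on the needles of any other potential.

We will recognize potentials, and compute their needle densities, by the next two lemmas.

\begin{lemma}\label{lm:cal}
Let $\varphi$ be $1$-Lipschitz, and let $X$ be a bounded vector field of compact support with $\Div X=h$ in the sense of distributions and $d\varphi(X)=F(X)$ almost everywhere.
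Then $\varphi$ is a potential whenever $f_0-f_1=\ve h$ with $\ve>0$.
\end{lemma}

\begin{proof}
For a $1$-Lipschitz function $\phi$ we have $-\int h\phi\,d\fm=\int d\phi(X)\,d\fm\le\int F(X)\,d\fm$, with equality for $\phi=\varphi$.
\end{proof}

\begin{lemma}\label{lm:Fubini}
Let $V\subset\R^{n-1}$ be open and $I$ an interval.
Let $\Phi:V\times I\lra M$ be a bi-Lipschitz embedding whose curves $\Phi(z,\cdot)$ are geodesics, and write $\Phi^*\fm=J\,dz\,dt$.
Suppose that, for some open subinterval $I_0$, the arcs $\Phi(z,I_0)$ lie on mutually distinct needles $\gamma_z$.
Then, for almost every $z$, the density $\rho_{\gamma_z}$ is proportional to $J(z,\cdot)$ on the whole subinterval of $I$ along which $\Phi(z,\cdot)$ follows $\gamma_z$.
\end{lemma}

\begin{proof}
On the union of these arcs, Fubini's theorem gives a disintegration of $\fm$ over the needles with conditional densities $J(z,\cdot)$.
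Disintegrations are unique up to a factor on each needle.
\end{proof}

\section{A planar example}\label{sc:ex}

This section is not used later, but it shows the whole mechanism in closed form.
Let $(t,y)$ be the coordinates of the Euclidean plane.
Take a smooth function $\beta\ge0$ with $\supp\beta=[-2,-1]$, and a smooth function $\chi\ge0$ supported in $[-1/2,1/2]$ and equal to $1$ near $0$.
Put $k(t):=\beta'(t)+\beta(t)/(3+t)$ and
\[ h(t,y):=\begin{cases}
k(t)\,\chi\big(\frac{y}{3+t}\big)-k(-t)\,\chi\big(\frac{y}{3-t}\big) & \text{for } y\ge0,\\[2pt]
\{k(t)-k(-t)\}\,\chi(y) & \text{for } y\le0.
\end{cases} \]
Near the axis $\{y=0\}$ both expressions equal $k(t)-k(-t)$.
Hence $h\in\cC_c^\infty(\R^2)$.

Consider the distance functions
\[ u_1:=\sqrt{(3+t)^2+y^2}-3\ \ge\ t\ \ge\ u_2:=3-\sqrt{(3-t)^2+y^2}. \]
On the strip $\{|t|<3\}$, define $\varphi:=t$ for $y\le0$ and $\varphi:=\max\{\min\{u_1,0\},u_2\}$ for $y\ge0$.
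The two definitions agree on the axis, so $\varphi$ is $1$-Lipschitz, and we extend it to $\R^2$.
Next set $K(t):=\int_{-\infty}^t\{k(s)-k(-s)\}\,ds$ and
\[ X:=\begin{cases}
\beta(t)\chi\big(\frac{y}{3+t}\big)\big(1,\frac{y}{3+t}\big)+\beta(-t)\chi\big(\frac{y}{3-t}\big)\big(1,-\frac{y}{3-t}\big) & \text{for } y>0,\\[2pt]
K(t)\chi(y)\,(1,0) & \text{for } y<0.
\end{cases} \]
The function $K$ is even, and $K(t)=\beta(t)+\int_{-2}^t\beta(s)(3+s)^{-1}ds\ge0$ for $t\le0$.
We have $\Div X=h$ in each open half-plane, and $X$ is tangent to the axis from both sides.
Thus $\Div X=h$ on $\R^2$.
In the upper half-plane, $\varphi=u_1$ on the support of the first term of $X$ and $\varphi=u_2$ on that of the second.
Therefore $d\varphi(X)=|X|$, and $\varphi$ is a potential by Lemma~\ref{lm:cal}.

The needles carrying mass are horizontal below the axis.
Above it they emanate from $(-3,0)$ or head for $(3,0)$.
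Their densities are proportional to $1$, $3+t$ and $3-t$, respectively, and \eqref{eq:sigma} gives $\sigma=\ve|X|$.
For $|t|<1$ and small $|y|$ we obtain
\[ \sigma=0\quad\text{if } y>0,\qquad
\sigma=\ve\int_{-2}^{-1}\frac{\beta(s)}{3+s}\,ds>0\quad\text{if } y<0 . \]

\section{Construction of the needles}\label{sc:con}

\subsection{Families of rays}

Fix a nonempty open set $O\subset M$ and a point $o\in O$.
Take $p\ne o$ so close to $o$ that $u_0:=d(p,\cdot)-d(p,o)$ is smooth near $o$.
Choose coordinates $z\in\R^{n-1}$ centered at $o$ on the hypersurface $N:=\{u_0=0\}$, and let $\Phi_0(z,t)$ be the flow of $\nabla u_0$ starting from $N$.
We write $B_r$ for the open ball of radius $r$ about $0$ in $\R^{n-1}$.

Multiplying $F$ by a constant does not affect our theorems.
After doing so and dilating $z$, we may assume the following for some $L>7$.
The map $\Phi_0$ embeds a neighborhood of $Q:=\overline{B_L}\times[-L,L]$ into $O$, and all minimal geodesics between points of
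\[ \Omega:=\Phi_0\big(B_3\times(-6,6)\big) \]
stay in a compact subset of the interior of $\Phi_0(Q)$.

We call $a\in\cC^{1,1}(\R^{n-1})$ \emph{admissible} if $\supp a\subset\overline{B_2}$ and $\|a\|_{\cC^{1,1}}\le\ve_0$, where $\ve_0>0$ is fixed in the next lemma.
At the point $z\in N$ there is a unique unit covector near $du_0$ whose restriction to $N$ is $da(z)$.
Let $\Phi_a(z,\cdot)$ be the geodesic which passes through $z$ at time $a(z)$, with velocity the Legendre transform of this covector.

\begin{lemma}\label{lm:rays}
If $\ve_0$ is small enough, then the following hold for admissible $a$ and $a'$.
\begin{enumerate}[{\rm(i)}]
\item
$\Phi_a$ is a bi-Lipschitz embedding of $Q$ and agrees with $\Phi_0$ for $|z|\ge2$.
In the coordinates given by $\Phi_0$, it moves points by at most $1/10$.
The function $u_a$ defined by $u_a(\Phi_a(z,t))=t$ is $\cC^{1,1}$, satisfies $\nabla u_a=\del_t\Phi_a$, and is $1$-Lipschitz on $\Omega$.
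\item
For $t\ge a(z)$ we have $u_{a'}(\Phi_a(z,t))\le t-a(z)+a'(z)$ in $\Omega$.
If $a\ge a'$, then $u_a\ge u_{a'}$ on $\Omega$.
\item
We have $\Phi_a^*\fm=J_a\,dz\,dt$, where $J_a$ is a fixed positive smooth function of $z$, $t$ and the $2$-jet of $a$ at $z$.
Over an open set on which $a$ is smooth, $u_a$ is smooth and $\del_t\log J_a=\Div\nabla u_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $\Phi_a(z,t)$ is a smooth function of $(z,t,a(z),da(z))$.
Hence $\Phi_a$ is $O(\ve_0)$-close to $\Phi_0$ in the Lipschitz norm, and its Jacobian has the stated form.
For smooth $a$, the method of characteristics shows that $u_a$ solves $F(\nabla u_a)=1$ with $u_a|_N=a$ and $\nabla u_a=\del_t\Phi_a$.
The general case follows by mollifying $a$.
Integrating $du_a$ along minimal geodesics gives the Lipschitz property.
The formula for $\del_t\log J_a$ is Liouville's formula.

Integrating $du_{a'}$ along $\Phi_a(z,\cdot)$ from $N$ gives the inequality in (ii).
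This proves $u_a\ge u_{a'}$ where $u_0\ge0$.
Where $u_0\le0$, we integrate $du_a$ along the rays of $a'$ up to $N$ instead.
\end{proof}

We now fix an initial block.
Take $\chi\in\cC_c^\infty(B_2)$ with $\chi\ge0$ and $\chi>0$ on $B_{3/2}$.
Take a smooth function $\beta\ge0$ with $\supp\beta=[1,4]$ and $\beta'>0$ on $(1,3]$.
In the coordinates $\Phi_0$, put
\[ X_0:=\frac{\chi(z)\beta(t)}{J_0}\nabla u_0,\qquad h_0:=\Div X_0=\frac{\chi(z)\beta'(t)}{J_0}. \]

\subsection{Stacks}

Our potentials are assembled from finitely many ordered families of rays.
As the level of the potential grows, one passes from each family to a lower one.

\begin{definition}[Stacks]\label{df:stack}
A \emph{stack} consists of admissible functions $a_1\ge\cdots\ge a_m$, numbers $4<b_1<\cdots<b_m=5$, and a function $h\in\cC_c^\infty(\Omega)$, which together with the $1$-Lipschitz function
\[ U:=\max_{1\le i\le m}\min\{u_{a_i},b_i\}\qquad\text{on }\Omega \]
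satisfy the following.
\begin{enumerate}[(S1)]
\item
Each $a_i$ has $\cC^{1,1}$-norm less than $\ve_0$, and is smooth outside a given finite union of round spheres, called the \emph{interfaces}.
\item
$h\ge h_0$ on $\{u_0<3\}$, and $U(\supp h)$ contains none of $b_1,\ldots,b_m$.
\item
There is a bounded vector field $X$ supported in $\Phi_0(\overline{B_2}\times[1,11/2])$ with $\Div X=h$ and $dU(X)=F(X)$ almost everywhere.
\end{enumerate}
\end{definition}

The data $m=1$, $a_1=0$, $h=h_0$ form a stack, which we call the \emph{initial stack}.
By Lemma~\ref{lm:cal}, any $1$-Lipschitz extension of $U$ is a potential for every $h$-pair.
By Lemma~\ref{lm:rays}(ii),
\begin{equation}\label{eq:U}
U=u_{a_1}\ \text{ on }\{u_{a_1}<b_1\},\qquad U>1/2\ \text{ on }\supp h.
\end{equation}
Moreover, for every admissible $a$ and $z\in B_1$, (S2) and (S3) imply
\begin{equation}\label{eq:source}
h\big(\Phi_a(z,t)\big)\ge0\ \text{ for }0\le t\le\tfrac52,\qquad
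h\big(\Phi_a(z,t)\big)>0\ \text{ for }\tfrac32\le t\le\tfrac52 .
\end{equation}

\subsection{Attaching a block}

The next proposition is the core of the article.
It adds a weak block which is attached to the rays over a ball $\Delta$ and detached from the surrounding rays.

\begin{proposition}\label{pr:attach}
Let a stack, a nonempty open set $V_0\subset B_1$, and numbers $l\in\N$, $\kappa>0$ be given.
Then there are open balls $\Delta$ and $V$ with $\overline\Delta\subset V\subset V_0$, where $V$ misses all the interfaces, and a new stack with the additional interface $\Sigma:=\del\Delta$.
Writing $a_i'$, $h'$, $U'$ for its data, we have the following.
\begin{enumerate}[{\rm(i)}]
\item
$a_1'=a_1$ outside $\Delta$, $\|a_1'-a_1\|_{\cC^{1,1}}<\kappa$, and $\|h'-h\|_{\cC^l}<\kappa$.
\item
At each $z\in\Sigma$, the $2$-jet of $a_1'$ has limits from inside and from outside $\Delta$.
If $J^{\mathrm{in}}$ and $J^{\mathrm{out}}$ are the corresponding limits of $J_{a_1'}$, then $J^{\mathrm{in}}(z,t)/J^{\mathrm{out}}(z,t)$ is strictly decreasing in $t\in[0,5]$.
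\item
There is an interval $[t_1,t_2]\subset(4,5)$ such that $U'(\Phi_{a_1'}(z,t))=t$ for $z\in V$ and $0\le t\le t_2$.
For $t\in[t_1,t_2]$, the flux
\[ \int_0^t h'\big(\Phi_{a_1'}(z,s)\big)J_{a_1'}(z,s)\,ds \]
vanishes for $z\in V\setminus\overline\Delta$, and agrees for $z\in\Delta$ with a positive continuous function on $\overline\Delta\times[t_1,t_2]$.
\end{enumerate}
\end{proposition}

We divide the proof into five steps.

\begin{step}[The old flow]
The interfaces and the boundaries of the closed sets $\{a_i=a_1\}$ are nowhere dense.
Hence we can choose a ball $V$, whose closure lies in $V_0$ and misses the interfaces, and an index $j$ such that
\[ a_1=\cdots=a_j>a_{j+1}\qquad\text{on }\overline V. \]
Conditions involving $a_{j+1}$ are void if $j=m$.
Write $u,\Phi,J$ for $u_{a_1},\Phi_{a_1},J_{a_1}$, put $b:=b_j$, and let $\cT\subset\Omega$ be the tube formed by the rays $\Phi(z,\cdot)$ with $z\in V$.
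By (S2) there is $c\in(4,b)$, larger than $b_{j-1}$ if $j>1$, such that
\begin{equation}\label{eq:free}
U(\supp h)\cap[c,b]=\emptyset .
\end{equation}

In $\cT$ we have $U=u$ where $u<b$, and $U\ge b$ elsewhere.
By Lemma~\ref{lm:rays}(ii), $U$ equals the constant $b$ on $\cT\cap\{b\le u\le b+\kappa_0\}$ for some $\kappa_0>0$.
Thus (S3) shows that $X=w\nabla u$ on $\cT\cap\{u<b+\kappa_0\}$, where $w\ge0$ and $w=0$ for $u>b$.
The equation $\Div X=h$ reads $\del_t(wJ)=hJ$, so that
\[ wJ=\int_0^t hJ\,ds . \]
Consequently $w$ is smooth.
It vanishes for $c\le t\le b$ by \eqref{eq:free}, and it is positive for $2\le t\le5/2$ by \eqref{eq:source}.
\end{step}

\begin{step}[Bending the rays]
Take a ball $\Delta=\{\xi<0\}$ with $\overline\Delta\subset V$, where $\xi(z)=|z-z_0|^2-r^2$.
Take $\psi\in\cC_c^\infty(V)$ with $\psi\ge0$ and $\psi=\xi^2$ near $\overline\Delta$.
For small $s$, let $u^s,\Phi^s,J^s$ be the objects associated with $a_1-s\psi$.
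They are smooth on $\cT$ and depend smoothly on $s$.

The $1$-jet of $\psi$ vanishes on $\Sigma$ and outside $\supp\psi$, so the rays over these sets do not depend on $s$.
Hence neither does the tube $\cT$, nor the hypersurface $\widehat\Sigma$ formed by the rays over $\Sigma$, nor the tube $\widehat\Delta$ formed by the rays over $\Delta$.
Let $\hat\xi$ and $\hat\psi$ be the extensions of $\xi$ and $\psi$ which are constant along the rays of $u$.
Since $\nabla u^s-\nabla u$ vanishes for $s=0$ and on $\widehat\Sigma$, we can write
\begin{equation}\label{eq:Y}
\nabla u^s-\nabla u=s\,\hat\xi\,Y_s
\end{equation}
with a vector field $Y_s$ that is smooth in all variables.

Differentiating $F(\nabla u^s)=1$ at $s=0$, we see that $\del_su^s|_{s=0}$ is constant along the rays of $u$.
It therefore equals $-\hat\psi$.
It follows that $Y_0=-2g^*(d\hat\xi,\cdot)$ on $\widehat\Sigma$, and so, for all small $s$,
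\begin{equation}\label{eq:sign}
Y_s\hat\xi<0\qquad\text{on }\widehat\Sigma .
\end{equation}
Taking the divergence in \eqref{eq:Y} gives
\begin{equation}\label{eq:ratio}
\del_t\log\frac{J^s}{J}=s\,Y_s\hat\xi\qquad\text{on }\widehat\Sigma .
\end{equation}

Fix levels $c<t_1<t_2<b_*<c_1<c_3<b$.
Fix a smooth function $\beta_*$ which is positive on $(c_1,c_3)$, vanishes elsewhere, and satisfies $\beta_*'/\beta_*\to-\infty$ as $t\uparrow c_3$.
Then fix $\eta>0$ so small that:
\begin{itemize}
\item \eqref{eq:sign} holds for $0\le s\le\eta$, and $du(\nabla u^\eta)>0$ on $\cT$;
\item $u^\eta$ takes values in a compact subset of $(b_*,b)$ on $\cT\cap\{c_1\le u\le c_3\}$;
\item $a_j-\eta\psi>a_{j+1}$ on $\overline V$, and the norm bound in (S1) survives any perturbation of an $a_i$ by a function equal to $-s\psi$ on $\Delta$ and to $-s'\psi$ outside $\Delta$, with $s,s'\in[0,\eta]$.
\end{itemize}
The remaining parameter $\delta\in(0,\eta)$ will be chosen last.
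In Steps~3 and 4 we use the coordinates $(z,t)$ given by $\Phi^\delta$, with $0\le t\le c_3$.
\end{step}

\begin{step}[Balance near the interface]
The new block will be the divergence of
\[ \delta Z_\delta,\qquad Z_\delta:=\lambda_\delta(z)\,\beta_*(t)\,\nabla u^\eta , \]
for a suitable function $\lambda_\delta\ge0$.
It is automatically balanced along the rays of $u^\eta$.
We choose $\lambda_\delta$ so that, near $\Sigma$, the sum $h+\delta\Div Z_\delta$ is balanced along the rays of $u^\delta$.

Let $W^z$ denote the $z$-component of a vector field $W$.
If $W$ vanishes at $t=0$ and $t=c_3$, then
\[ \int_0^{c_3}(\Div W)J^\delta\,dt=\Div_z\int_0^{c_3}W^zJ^\delta\,dt, \]
where $\Div_z$ is the Euclidean divergence.
We have $(\nabla u^\delta)^z=0$.
Hence, by \eqref{eq:Y},
\[ \int_0^{c_3}w\,(\nabla u)^zJ^\delta\,dt=\delta\,\xi A_\delta,\qquad
\int_0^{c_3}\beta_*\,(\nabla u^\eta)^zJ^\delta\,dt=-\xi B_\delta , \]
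for vector fields $A_\delta$, $B_\delta$ near $\Sigma$ which are smooth in $(\delta,z)$ up to $\delta=0$.
On $\Sigma$, \eqref{eq:sign} gives
\begin{equation}\label{eq:AB}
A_0\xi=-\int_0^{c_3}w\,(Y_0\hat\xi)J\,dt>0,\qquad
B_0\xi=-\eta\int_0^{c_3}\beta_*\,(Y_\eta\hat\xi)J\,dt>0 .
\end{equation}
The balance condition becomes
\begin{equation}\label{eq:ODE}
\Div_z(\lambda_\delta\,\xi B_\delta)=\Div_z(\xi A_\delta).
\end{equation}

For small $\delta$, the field $B_\delta$ is transversal to $\Sigma$.
Use its flow as coordinates $(\theta,s)\in\Sigma\times(-s_0,s_0)$, with $s_0$ independent of $\delta$, and write $dz=\omega\,d\theta\,ds$.
Then \eqref{eq:ODE} is solved by
\[ \lambda_\delta:=\frac{1}{\omega\xi}\int_0^s\omega\Div_z(\xi A_\delta)\,ds' . \]
Since $\xi/s$ is smooth and nonzero, $\lambda_\delta$ is smooth in $(\delta,z)$.
On $\Sigma$ it equals $A_\delta\xi/B_\delta\xi$, which is positive.
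Using a partition of unity independent of $\delta$, we modify $\lambda_\delta$ away from $\Sigma$ so that it is nonnegative, compactly supported in $V$, and positive on $\overline\Delta$.
Equation \eqref{eq:ODE} still holds on a fixed neighborhood of $\Sigma$.

Finally,
\[ \Div Z_\delta=\lambda_\delta\,\beta_*'\,du^\delta(\nabla u^\eta)+\beta_*\Div(\lambda_\delta\nabla u^\eta). \]
By the choice of $\beta_*$, there is $c_2\in(c_1,c_3)$ such that, for all small $\delta$,
\begin{equation}\label{eq:sink}
\Div Z_\delta\le0\qquad\text{on }\overline\Delta\times[c_2,c_3].
\end{equation}
\end{step}

\begin{step}[Positivity of the flux]
Define $e_\delta$ on $\overline\Delta\times[0,c_3]$ by
\begin{equation}\label{eq:e}
\int_0^t(h+\delta\Div Z_\delta)J^\delta\,ds=wJ^\delta+\delta e_\delta(z,t).
\end{equation}
The left-hand side equals $wJ$ for $\delta=0$.
Hence $e_\delta$ is smooth in $(\delta,z,t)$ up to $\delta=0$.
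We claim that
\begin{equation}\label{eq:epos}
e_0>0\qquad\text{on }\Sigma\times[2,c_2].
\end{equation}

On $\widehat\Sigma$, \eqref{eq:Y} yields
\[ h=\Div(w\nabla u^\delta)-\delta\,w\,Y_\delta\hat\xi,\qquad
\Div Z_0=\Div(\lambda_0\beta_*\nabla u)+\eta\lambda_0\beta_*\,Y_\eta\hat\xi . \]
Integrating along the ray, we obtain
\[ e_0=-\int_0^tw\,(Y_0\hat\xi)J\,ds+\lambda_0\beta_*J+\eta\lambda_0\int_0^t\beta_*\,(Y_\eta\hat\xi)J\,ds . \]
For $2\le t\le c_1$ only the first term is present, and it is positive by \eqref{eq:sign}.
For $c_1\le t\le c_2$ the first term equals $A_0\xi=\lambda_0B_0\xi$.
Then \eqref{eq:AB} gives
\[ e_0=\lambda_0\beta_*J-\eta\lambda_0\int_t^{c_3}\beta_*\,(Y_\eta\hat\xi)J\,ds>0 . \]
This proves \eqref{eq:epos}.

By \eqref{eq:epos} and Step~3, there is a compact set $K\subset\Delta$ such that, for all small $\delta$,
\[ e_\delta>0\ \text{ on }(\overline\Delta\setminus K)\times[2,c_2],\qquad
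e_\delta(\cdot,c_3)=0\ \text{ on }\overline\Delta\setminus K . \]
Over $K$ we restore both properties by adding a source and a sink.
Take $q\in\cC_c^\infty(\Delta)$ with $q\ge0$ and with $q>|e_\delta|$ on $K\times[2,c_3]$ for all small $\delta$.
Take smooth functions $\theta_1,\theta_2\ge0$ of integral $1$, supported in $(3/2,2)$ and $(c_2,c_3)$, respectively.
Set
\begin{equation}\label{eq:h'}
h':=h+\delta\Div Z_\delta+\frac{\delta}{J^\delta}\Big\{q(z)\theta_1(t)-\big(q(z)+e_\delta(z,c_3)\big)\theta_2(t)\Big\},
\end{equation}
where the last term is extended by zero outside $\widehat\Delta$.
This term has compact support in $\widehat\Delta$.
Hence $h'$ is smooth, and $h'-h=O(\delta)$ in $\cC^l$.

Consider the flux $G(z,t):=\int_0^th'J^\delta\,ds$ on $\overline\Delta\times[0,c_3]$.
For $t\le2$ we have $G\ge0$ by \eqref{eq:source}.
For $2\le t\le c_2$,
\begin{equation}\label{eq:G}
G=wJ^\delta+\delta(e_\delta+q)>0 .
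\end{equation}
Moreover $G(z,c_3)=0$.
On $\overline\Delta\times[c_2,c_3]$ we have $h'\le0$, by \eqref{eq:free} and \eqref{eq:sink}.
Therefore $G\ge0$ there as well.
\end{step}

\begin{step}[The new stack]
Put $a_i':=a_i-\delta\psi1_\Delta$ for $i\le j$, and keep $a_i$ for $i>j$.
Between $a_j'$ and $a_{j+1}$ insert the function
\[ a_*:=\begin{cases}a_j-\delta\psi&\text{on }\Delta,\\ a_j-\eta\psi&\text{outside }\Delta.\end{cases} \]
These functions are $\cC^{1,1}$ and ordered, and they satisfy (S1) by the choice of $\eta$.
Assign the level $b_*$ to $a_j'$ and the level $b$ to $a_*$, and keep the other levels.

The resulting function $U'$ agrees with $U$ outside $\cT$ and on $\{U>b\}$.
In $\cT$ we have
\begin{align*}
U'&=u^\delta &&\text{on }\widehat\Delta\cap\{u^\delta<b\},\\
U'&=u &&\text{on }\{u<b_*\}\setminus\widehat\Delta,\\
U'&=u^\eta &&\text{on }\{b_*<u^\eta<b\}\setminus\widehat\Delta.
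\end{align*}
Extend $G$ by zero for $t\notin[0,c_3]$, and define
\[ X':=\begin{cases}
(G/J^\delta)\nabla u^\delta&\text{on }\widehat\Delta\cap\{u<b\},\\
X+\delta Z_\delta&\text{on }(\cT\setminus\widehat\Delta)\cap\{u<b\},\\
X&\text{elsewhere.}
\end{cases} \]
This field is tangent to $\widehat\Sigma$ from both sides, vanishes in $\cT$ near the level $u=b$, and agrees with $X$ near the lateral boundary of $\cT$.
Hence $\Div X'=h'$.

Outside $\widehat\Delta$, the fields $X$ and $Z_\delta$ have disjoint supports in $\cT\cap\{u<b\}$, on which $U'$ equals $u$ and $u^\eta$, respectively.
Recall also that $G\ge0$, and that $X=0$ almost everywhere on $\{U=b\}$.
It follows that $dU'(X')=F(X')$ almost everywhere, and (S3) holds.

The only term added to $h$ in $\{u_0<3\}$ is nonnegative.
On $\supp h$ we have $U'=U+O(\delta)$.
On the supports of the added terms, $U'$ takes values in $(3/2,2)$ or in $(b_*,b)$.
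Together with \eqref{eq:free}, this gives (S2) for small $\delta$.

Thus we have a stack, and (i) holds for small $\delta$.
Assertion (ii) follows from \eqref{eq:sign} and \eqref{eq:ratio}.
For $t\in[t_1,t_2]$, the flux in (iii) equals $wJ=0$ outside $\overline\Delta$ and is given by \eqref{eq:G} in $\Delta$.
This completes the proof of Proposition~\ref{pr:attach}.\qed
\end{step}

\section{Discontinuity of the solutions}\label{sc:proof}

\subsection{Proof of Theorem~\ref{th:A}}

Apply Proposition~\ref{pr:attach} once to the initial stack.
We drop the primes, write $\Phi,J$ for $\Phi_{a_1},J_{a_1}$, and let $\varphi$ be a $1$-Lipschitz extension of $U$.
It is a potential for every $h$-pair.

For $z\in V$, the arc $\Phi(z,[0,t_2])$ lies on a needle.
These needles are distinct, since a needle meets each level of $\varphi$ at most once.
By \eqref{eq:U}, they do not meet $\supp h$ at levels $t\le1/2$.
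Lemma~\ref{lm:Fubini} and \eqref{eq:sigma} therefore give
\[ \sigma\big(\Phi(z,t)\big)=\frac{\ve}{J(z,t)}\int_0^thJ\,ds\qquad\text{for }0\le t\le t_2 . \]
By Proposition~\ref{pr:attach}(iii), $\sigma$ jumps from zero to a positive value across the hypersurface $\Phi(\Sigma\times(t_1,t_2))$.
This proves (ii).

To prove (i), suppose that an optimal coupling is induced on $O$ by a continuous map $S$.
Consider the open set
\[ E:=\big\{(z,t)\in V\times(0,t_1)\ \big|\ \varphi\big(S(\Phi(z,t))\big)>t_1\big\}. \]
For $z\notin\overline\Delta$, no mass crosses the level $t_1$, by \eqref{eq:cross}.
Since $f_0>0$, the part of $E$ over $V\setminus\overline\Delta$ is null, and hence empty.
As $E$ is open, it has no points over $\Sigma$ either.
By continuity,
\[ \varphi\circ S\le t_1\qquad\text{on }\Phi\big(\Sigma\times[1/2,t_1]\big). \]

Let $\kappa\in(0,t_2-t_1)$.
For all $z\in\Delta$ close enough to $\Sigma$, uniform continuity gives $\varphi\circ S\le t_1+\kappa$ on $\Phi(z,[1/2,t_1])$.
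By \eqref{eq:cross}, no mass crosses the level $1/2$ on these needles.
Hence, for almost every such $z$, all the mass crossing the level $t_1$ lands in $(t_1,t_1+\kappa]$.
Using \eqref{eq:cross} once more, we obtain
\[ \ve\int_0^{t_1}hJ\,dt\le\int_{t_1}^{t_1+\kappa}f_1J\,dt\le C\kappa , \]
with $C$ independent of $z$ and $\kappa$.
The left-hand side is bounded below by a positive constant on $\Delta$.
Letting $\kappa\downarrow0$ gives a contradiction.\qed

\subsection{Proof of Theorem~\ref{th:B}}

Let $\{V_k\}_{k\in\N}$ be a countable base of nonempty open subsets of $B_1$.
Starting from the initial stack, apply Proposition~\ref{pr:attach} successively with $V_0=V_k$, $l=k$ and $\kappa=2^{-k}$.
Denote by $a^{(k)}$ the top function of the $k$-th stack, by $h_k$ and $U_k$ its other data, and by $\Sigma_k=\del\Delta_k$ its new interface.

Then $a^{(k)}$ converges in $\cC^{1,1}$ to an admissible function $a$, and $h_k$ converges in $\cC^\infty$ to a function $h\in\cC_c^\infty(\Omega)$ of mean zero which satisfies \eqref{eq:source}.
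A subsequence of $U_k$ converges uniformly to a $1$-Lipschitz function $U$.
For every $1$-Lipschitz function $\phi$ we have $\int h_k\phi\,d\fm\ge\int h_kU_k\,d\fm$, and this passes to the limit.
Hence any $1$-Lipschitz extension of $U$ is a potential for every $h$-pair.
Moreover, $U=u_a$ on $\{u_a<4\}$ by \eqref{eq:U}, and $1/2\le U\le5$ on $\supp h$.

Write $\Phi,J$ for $\Phi_a,J_a$ and put
\[ R:=\Phi\big(B_1\times(2,5/2)\big),\qquad S_k:=\Phi\big(\Sigma_k\times(2,5/2)\big). \]
The union of the $S_k$ is dense in $R$.
By Lemma~\ref{lm:Fubini}, \eqref{eq:sigma} and \eqref{eq:T}, for almost every $(z,t)\in B_1\times(2,5/2)$ we have
\begin{equation}\label{eq:limit}
\sigma\big(\Phi(z,t)\big)=\ve\int_0^th\,\frac{J(z,s)}{J(z,t)}\,ds,\qquad
\int_t^{\tau}f_1\,\frac{J(z,s)}{J(z,t)}\,ds=\sigma\big(\Phi(z,t)\big),
\end{equation}
where $T(\Phi(z,t))=\Phi(z,\tau)$ and the integrands are evaluated at $\Phi(z,s)$.
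Here $\tau\le5$, because the needle is balanced and does not meet $\supp h$ above the level $5$, so that no mass crosses this level.
By \eqref{eq:source}, we have $f_0>f_1$ and $\sigma>0$ on $R$.

Fix $k$.
For $i>k$, the difference $a^{(i)}-a^{(i-1)}$ is supported in $\overline{\Delta_i}$, which is disjoint from $\Sigma_k$.
These differences are summable in $\cC^{1,1}$.
Therefore the $2$-jet of $a-a^{(k)}$ tends essentially to zero at $\Sigma_k$.
In particular, $S_k$ is a smooth hypersurface.
Furthermore, at each $z\in\Sigma_k$ the function $J$ has essential limits $J^{\mathrm{in}}$ and $J^{\mathrm{out}}$ from the two sides, uniformly in $t$, and they are the same as for $a^{(k)}$.
By Proposition~\ref{pr:attach}(ii),
\begin{equation}\label{eq:mono}
\frac{J^{\mathrm{in}}(z,s)}{J^{\mathrm{in}}(z,t)}>\frac{J^{\mathrm{out}}(z,s)}{J^{\mathrm{out}}(z,t)}\quad\text{for }s<t,
\end{equation}
and the reverse inequality holds for $s>t$.

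Since $f_1$ is positive and continuous on $O$, \eqref{eq:limit} shows that $\sigma$ and $\tau$ have essential limits from both sides of $S_k$.
They are given by the same formulas with $J^{\mathrm{in}}$ or $J^{\mathrm{out}}$ in place of $J$.
The first formula, together with \eqref{eq:source} and \eqref{eq:mono}, gives $\sigma^{\mathrm{in}}>\sigma^{\mathrm{out}}$.
In the second formula, the integrand is smaller on the inner side while the right-hand side is larger.
Hence $\tau^{\mathrm{in}}>\tau^{\mathrm{out}}$.
Thus both $\sigma$ and $T$ jump across $S_k$.\qed

\section{Disjoint convex supports}\label{sc:sep}

We prove Theorem~\ref{th:C}.
It is enough to treat $n=3$.
For larger $n$ we multiply both bodies by a unit cube and keep the same potential.

The mass balance imposes one condition on each needle, whereas in $\R^3$ the density of a needle has two free parameters.
We exploit this by means of a classical function from elliptic theory, whose Laplacian is continuous but whose Hessian is not.
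For $z=(z_1,z_2)\in\R^2$, put
\[ \vartheta(z):=\sin\log\log\frac1{|z|},\qquad a(z):=\delta\,\chi(z)\,z_1z_2\,\vartheta(z), \]
where $\chi$ is a smooth cut-off function supported in $\{|z|<1/3\}$ and equal to $1$ near $0$.
Then $a$ is $\cC^{1,1}$ and smooth away from $0$.
The map $P:=\nabla a/\sqrt{1-|\nabla a|^2}$ satisfies
\[ DP=\delta\vartheta\begin{pmatrix}0&1\\1&0\end{pmatrix}+o(1)\qquad\text{as }z\to0 . \]
Therefore $H:=\tr DP\to0$, while $K:=\det DP=-\delta^2\vartheta^2+o(1)$ has no limit.

Fix $\delta>0$ so small that $P$ is $(1/10)$-Lipschitz.
Then $\Phi(z,t):=(z+tP(z),t)$ is a bi-Lipschitz self-map of the slab $\R^2\times[-2,2]$.
It preserves each disc $D\times\{t\}$, where $D$ is the closed unit disc, and its Jacobian is $J=1+tH+t^2K$.
The function
\[ \varphi\big(\Phi(z,t)\big):=a(z)+t\sqrt{1+|P(z)|^2} \]
has the unit gradient $(P,1)/\sqrt{1+|P|^2}$.
Hence it is $1$-Lipschitz on the slab.

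Up to a common normalizing factor, let $f_0:=1$ on $D\times[-2,-1]$, and define $f_1$ on $D\times[1,2]$ by
\[ f_1\big(\Phi(z,t)\big):=\frac{\int_{-2}^{-1}J\,ds}{\int_1^2J\,ds}
=\frac{1-\frac32H+\frac73K}{1+\frac32H+\frac73K}. \]
This function is positive.
It is continuous, since it tends to $1$ as $z\to0$.
The flux $G(z,t):=\int_{-2}^t(f_0-f_1)J\,ds$ is nonnegative and vanishes at $t=\pm2$.
Applying Lemma~\ref{lm:cal} to $X:=(G/J)(P,1)$, we see that any $1$-Lipschitz extension of $\varphi$ is a potential.

By Lemma~\ref{lm:Fubini} and \eqref{eq:sigma}, for $|t|<1$ and $z\to0$,
\[ \sigma\big(\Phi(z,t)\big)=\sqrt{1+|P|^2}\,\frac{G}{J}=\frac{1+\frac73K}{1+t^2K}+o(1). \]
Now $K$ is continuous away from $0$ and accumulates at both $0$ and $-\delta^2$.
Hence $\sigma$ has no essential limit at any point $(0,t)$ with $|t|<1$.

For $-2<t<-1$ we have $T(\Phi(z,t))=\Phi(z,\tau)$, where
\[ t+2+\frac K3(t^3+8)=\tau-1+\frac K3(\tau^3-1)+o(1). \]
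For $K=0$ the limiting equation has the solution $\tau=t+3$.
For $K=-\delta^2$ the same $\tau$ is a solution only if $t^3+8=(t+3)^3-1$, that is, only if $t=-1$ or $t=-2$.
Hence $T$ has no essential limit at any point $(0,t)$ with $-2<t<-1$.
All these points are interior to the needle along the axis.\qed

\section{Further problems}\label{sc:prob}

We close with some questions which our constructions do not answer.

\begin{enumerate}[(A)]
\item
\emph{Bounded variation.}
Theorem~\ref{th:A} rules out $W^{1,1}$-regularity of $\sigma$ for smooth data, and Dweik \cite{Dw} showed that data of bounded variation do not give $\sigma$ of bounded variation.
We do not know whether $\sigma$ has locally bounded variation when $f_0-f_1$ is smooth.
Nor do we know whether $\sigma$ and $T$ must then be continuous at almost every point.

\item
\emph{Stability.}
In our examples $f_0=f_1$ on the gap between two blocks.
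It would be interesting to know whether the discontinuity persists under small perturbations of the data, and in particular whether it occurs for real analytic densities.

\item
\emph{Smooth densities on disjoint convex bodies.}
The density $f_1$ in Theorem~\ref{th:C} is only continuous.
For smooth densities in this setting, the mass balance is formally a fully nonlinear elliptic equation on a cross-section of the needles.
The continuity of $\sigma$ should then depend on the regularity theory of this equation, and possibly on the dimension.
\end{enumerate}

\end{document}
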